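\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lem}[theor]{Lemma}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{defin}[theor]{Definition}
\newtheorem{rem}[theor]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\x}{\mathsf x}
\newcommand{\y}{\mathsf y}
\newcommand{\pf}{\noindent{\bf Proof.}~}
\newcommand{\epf}{\hfill$\blacksquare$\medskip}
\newcommand{\erem}{\hfill$\blacktriangleright$}

\begin{document}

\begin{center}
{\Large\bf Hecke Symmetries from Real Quadratic Fields}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
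\end{center}

\begin{abstract}
\noindent
For every odd $n\ge3$ we construct infinitely many irreducible Yang--Baxter matrices of type $GL(n)$
whose parameter $q$ is not a root of unity. They act on spaces of dimension
$(q^n-q^{-n})/(q-q^{-1})$, and their $R$-trace is proportional to the usual trace. The number $q^2$ is a
real quadratic unit, and the coefficients of the matrices are special values of the double sine
function. In height three we show that Weyl--Heisenberg systems of equiangular lines solve the
defining relations of the representation category of $SU_q(3)$. This gives an explicit compact quantum
group of Kac type which is monoidally equivalent to $SU_q(3)$ with $q=1+\sqrt2$. Its dual has
Kazhdan's property (T).
\end{abstract}

\tableofcontents

\section{Introduction}

A quantum matrix (QM-) algebra is generated by the entries of a matrix whose commutation relations are
governed by a Yang--Baxter matrix $R\in\operatorname{Aut}(V\otimes V)$. Cayley--Hamilton theorems for these
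algebras are known in the Hecke case \cite{GPS,IOP}, and the work of Ogievetsky and Pyatov has now
completed the symplectic and orthogonal cases, see \cite{OP,OPex}. These theorems apply to an
\emph{arbitrary} matrix $R$ of the given type. The degree of the identity is determined by the height of
$R$, and the dimension of $V$ plays no role. This raises a basic question: how far does the theory
reach beyond the deformations of the classical groups?

\medskip
Suppose that $q$ is not a root of unity. As far as we know, three sources of Hecke type matrices of
finite height have been available. The first consists of the standard matrices \cite{FRT} and their
diagonal and Belavin--Drinfeld twists \cite{ESS,IO}. The second consists of the matrices of height two
attached to bilinear forms \cite{Gu,DVL}. The third is Gurevich's gluing of two solutions along a direct
sum \cite{Gu}. In height $n\ge3$ all these matrices are \emph{reducible}: there is a proper nonzero
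subspace $U\subset V$ such that $R$ or $R^{-1}$ maps $U\otimes V$ onto $V\otimes U$. All the excess of
$\dim V$ over the height comes from pieces of type $A_1$. The only example of a different nature that we
know in higher rank is a sporadic one of type $B_2$, built from the Higman--Sims graph \cite{Ja,Ku2}.

The same gap appears in the theory of compact quantum groups. Those with the fusion rules and the
dimensions of $SU(n)$ are classified for $q\neq1$ \cite{NY1}, but little is known when the dimensions are
allowed to change \cite{NY2}. In particular, we know of no earlier quantum group of Kac type with the
representation category of $SU_q(3)$, $q\ne1$. By Arano's theorem \cite{Ar}, the dual of such a quantum
group has property (T).

\medskip
In this paper we show that irreducible Hecke type matrices exist in abundance, and that they come from
the arithmetic of real quadratic fields. Let $n$ be odd, let $t=q^2+q^{-2}\ge3$ be an integer, and put
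$d=(q^n-q^{-n})/(q-q^{-1})$. Whenever $X^2-tX+1$ has a root modulo $d$, we obtain an irreducible matrix
of type $GL(n)$ on $\C^d\otimes\C^d$. It has the form
$$
R=\frac1d\sum_{\xi\in(\Z/d)^2}c(\xi)\;W(\xi)\otimes W(A\xi).
$$
Here the $W(\xi)$ are the clock and shift matrices and $A$ is an automorphism of $(\Z/d)^2$. Up to
explicit phases, the $c(\xi)$ are the products of double sine values which appear in Shintani's formula
for Stark units \cite{Sh,Ko}. For every odd $n$ the congruence is solvable for infinitely many $q$. There is
a parallel statement for even $n$. The new matrices also produce new Yang--Baxter matrices, and hence new
QM-algebras, of the orthogonal and symplectic types.

For $n=3$ a second, elementary, construction gives Hermitian matrices. We observe that the equations for
a Weyl--Heisenberg system of $d^2$ equiangular lines in $\C^d$ (a SIC-POVM \cite{Za}) coincide with the
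square relation of Kuperberg's $A_2$ spider \cite{Ku1}. This yields the quantum groups of Kac type
mentioned above.

\medskip
Several ingredients are borrowed. Braid group representations inside chains of twisted group algebras go
back to the Potts model \cite{TL} and to Goldschmidt and Jones \cite{GJ}; see also \cite{Ro,GKRZ}.
Appleby, Flammia and Kopp \cite{AFK} conjectured that the same special values, in the same dimensions $d$,
are the coefficients of idempotents, and related this to equiangular lines. To the best of our knowledge,
the finite five-term identity of section \ref{sec3}, its derivation by residues, and its application to
the quadratic relations of \cite{AFK} are due to Radchenko and Wheeler \cite{RW}. We cite that preprint
from memory and prove the version we need in full. We claim no novelty for section \ref{sec3} or for the
quadratic relation. Our contribution is the braid relation, the resulting Yang--Baxter matrices, and the
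link between equiangular lines and $SU_q(3)$.

\medskip
Two questions are left open here. We do not prove that the congruence can be satisfied in every even
height. Nor do we prove that there are infinitely many \emph{Hermitian} examples; see remark
\ref{rem-stark}.

\medskip
The material is arranged as follows.

Section \ref{sec2} fixes the terminology for Hecke type matrices. It shows that the partial traces alone
determine the height and force irreducibility, and that they also force $q^2$ to be a quadratic unit.

Section \ref{sec3} is analytic. In subsection \ref{sub31} we define a function $E$ on a finite abelian
group by means of the quantum dilogarithm. In subsection \ref{sub32} we prove its two basic identities.

Section \ref{sec4} contains the first main result. Subsection \ref{sub41} derives the Hecke algebra
relations from these identities. Subsection \ref{sub42} turns them into Yang--Baxter matrices, see theorem
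\ref{main} and corollary \ref{families}. Subsection \ref{sub43} treats the QM-algebras and the orthogonal and
symplectic types.

Section \ref{sec5} is independent of sections \ref{sec3} and \ref{sec4}. Subsection \ref{sub51} contains the
second main result, theorem \ref{sic}, on equiangular lines. Subsection \ref{sub52} gives the
seven-dimensional example and the application to property (T).

Proofs end with $\blacksquare$, and remarks end with $\blacktriangleright$.

\section{Yang--Baxter matrices}\label{sec2}

Throughout, $q>1$ is real, $i_q:=(q^i-q^{-i})/(q-q^{-1})$, and $V$ is a finite dimensional complex vector
space with identity operator $I$. For $R\in\End(V\otimes V)$ we write $R_i$ for $R$ acting in the factors
$i$ and $i+1$ of a tensor power of $V$. The trace over the $i$-th factor is denoted by $\Tr_{(i)}$.

\begin{defin}
A Hecke symmetry, or Hecke type Yang--Baxter matrix, is an operator $R\in\End(V\otimes V)$ such that
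\begin{equation}\label{hecke}
R_1R_2R_1=R_2R_1R_2,\qquad R^2=1+(q-q^{-1})R .
\end{equation}
It is reducible if $R$ or $R^{-1}$ maps $U\otimes V$ onto $V\otimes U$ for some subspace $0\ne U\ne V$.
Otherwise it is irreducible.
\end{defin}

The $q$-antisymmetrizers are the idempotents $a^{(i)}\in\End(V^{\otimes i})$ defined by
\begin{equation}\label{anti}
a^{(1)}=I,\qquad a^{(i+1)}=\frac1{(i+1)_q}\,a^{(i)}\,(q^i-i_qR_i)\,a^{(i)} .
\end{equation}
The matrix $R$ is of \emph{type $GL(n)$}, and has \emph{height} $n$, if $\operatorname{rk}a^{(n)}=1$ and
$a^{(n+1)}=0$.

The matrix $R$ is \emph{skew invertible} if the map $N\mapsto\Tr_{(2)}((I\otimes N)R)$ is a bijection of
$\End(V)$. The preimage of $I$ under this map is denoted by $D_R$. The functional $N\mapsto\Tr(D_RN)$ is
the \emph{$R$-trace}. If $D_R$ is invertible, $R$ is \emph{strict} skew invertible.

\begin{prop}\label{traces}
Let $n\ge2$, and let $R$ be a Hecke symmetry such that
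\begin{equation}\label{kac}
\dim V=n_q,\qquad \Tr_{(1)}R=\Tr_{(2)}R=q^nI .
\end{equation}
Then:
\begin{itemize}
\item[a)] $\operatorname{rk}a^{(i)}=n_q(n-1)_q\cdots(n-i+1)_q\big/\bigl(1_q2_q\cdots i_q\bigr)$, so $R$ is of type $GL(n)$;
\item[b)] $R$ is irreducible;
\item[c)] $q^2+q^{-2}$ is an integer, and if $n$ is even then so is $q+q^{-1}$.
\end{itemize}
\end{prop}

\pf a) We have $\Tr_{(i+1)}(q^i-i_qR_i)=q^in_q-i_qq^n=(n-i)_q$. Hence (\ref{anti}) gives
$(i+1)_q\Tr a^{(i+1)}=(n-i)_q\Tr a^{(i)}$. The rank of an idempotent equals its trace.

b) Both partial traces of $R^{-1}=R-(q-q^{-1})$ are equal to $q^{-n}I$. Suppose that $R^{\pm1}$ maps
$U\otimes V$ onto $V\otimes U$. Let $\Pi$ be a projector onto $U$, and put $\Pi_1=\Pi\otimes I$,
$\Pi_2=I\otimes\Pi$. Then $\Pi_2R^{\pm1}\Pi_1=R^{\pm1}\Pi_1$ and $\Pi_1R^{\mp1}\Pi_2=R^{\mp1}\Pi_2$. Taking
traces, we get
$$
\Tr(\Pi_1\Pi_2R)=q^n\dim U,\qquad \Tr(\Pi_1\Pi_2R^{-1})=q^{-n}\dim U .
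$$
Subtraction gives $(\dim U)^2=n_q\dim U$. So $U=0$ or $U=V$.

c) By a) and the $q$-binomial theorem, $\prod_{i=1}^n(X-q^{n+1-2i})\in\Z[X]$. So $q$ is an algebraic
unit, and every automorphism of $\overline{\mathbb Q}$ permutes the geometric progression
$q^{n-1},q^{n-3},\dots,q^{1-n}$. It must therefore send the ratio $q^2$ to $q^{\pm2}$. If $n$ is even,
then $q$ is a term of the progression, so its image is positive and equals $q^{\pm1}$.
\epf

Part c) tells us where to look for solutions of (\ref{kac}).

\section{Special values of the quantum dilogarithm}\label{sec3}

We fix an integer $t\ge3$ and the number $\tau>1$ with $\tau+\tau^{-1}=t$. It is irrational, and it is a unit of
the ring $\Lambda:=\Z+\Z\tau$. We write $v\in\mathbb Q(\tau)$ as $v=v_0+v_1\tau$ with rational $v_0,v_1$, and we put
$$
u\wedge v:=u_0v_1-u_1v_0,\qquad e(z):=\exp(2\pi\mathrm i z).
$$
Multiplication by $\tau$ has determinant one, so $\tau u\wedge\tau v=u\wedge v$.

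\subsection{A cocycle and its values at fixed points}\label{sub31}

Faddeev's quantum dilogarithm \cite{Fa} is, up to an exponential factor, the reciprocal of the double sine
function. We normalize it by
$$
\phi(z):=\exp\Bigl(-\int_{\mathbb R+\mathrm i0}\frac{\exp((z+1)y)}{(\exp y-1)(\exp\tau y-1)}\,\frac{dy}y\Bigr),
\qquad -1<\re z<\tau .
$$
It extends meromorphically to $\C$. We use only three standard properties, which follow from this formula
(see, e.g., \cite{FKV}).
\begin{itemize}
\item[(F1)] $\phi(z+\tau)=(1-e(z))\,\phi(z)$ and $\phi(z)=(1-e(z/\tau))\,\phi(z-1)$.
\item[(F2)] The zeros of $\phi$ are the points $r+s\tau$ with integers $r\ge0$, $s\ge1$. Its poles are the points
$r+s\tau$ with integers $r\le-1$, $s\le0$. All of them are simple.
\item[(F3)] $\phi(z)\to1$ as $\im z\to+\infty$, uniformly in vertical strips.
\end{itemize}

Let $\mathcal G$ be the group of the affine maps $z\mapsto\tau^iz+\lambda$ with $i\in\Z$, $\lambda\in\Lambda$. Let
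$o:\C\to\{0,1\}$ be the indicator function of the set $\{\lambda\in\Lambda:\lambda_1\le0\}$.

\begin{lem}\label{cocycle}
There is a unique family of nonzero meromorphic functions $\Phi_g$, $g\in\mathcal G$, with
$\Phi_{gh}(z)=\Phi_g(hz)\,\Phi_h(z)$ and
$$
\Phi_{z\mapsto z+1}=1,\qquad \Phi_{z\mapsto z+\tau}=\frac1{1-e(z)},\qquad \Phi_{z\mapsto z/\tau}=\phi .
$$
Each $\Phi_g$ has property {\rm(F3)}, and its order of vanishing at a point $z$ is $o(gz)-o(z)$.
\end{lem}

\pf The three maps generate $\mathcal G$. The defining relations say that the two translations commute, that
$(z+\tau)/\tau=z/\tau+1$, and that $(z-1)/\tau=z/\tau+\tau-t$. The first relation is respected because $e(z)$ is
$1$-periodic. The other two are respected by the two equations (F1).

It suffices to check the remaining assertions on the generators. For the translations they are clear. For the third
generator they are (F3) and (F2), because $((r+s\tau)/\tau)_1=-r$.
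\epf

Now fix a positive power $j=\tau^\ell$ and put
$$
\tilde\Lambda:=(j-1)^{-1}\Lambda,\qquad G:=\tilde\Lambda/\Lambda,\qquad |G|=j+j^{-1}-2 .
$$
Since $(1-j^{-1})\tilde\Lambda=\Lambda$ and $\Lambda$ is self-dual for the form $\wedge$, the formula
\begin{equation}\label{pairing}
\langle u,v\rangle:=e\bigl((1-j^{-1})u\wedge v\bigr)
\end{equation}
defines a nondegenerate $\tau$-invariant bicharacter on $G$. We shall see below that it is symmetric.

For $v\in\tilde\Lambda$ the map $g_v(z):=v+(z-v)/j$ belongs to $\mathcal G$ and fixes $v$. By lemma \ref{cocycle}, the
number $\Psi(v):=\Phi_{g_v}(v)$ is finite and nonzero. For $h\in\mathcal G$ we have $g_{hv}h=hg_v$, whence
$$
\Phi_{g_{hv}}(hz)=\Phi_{g_v}(z)\,\Phi_h(g_vz)/\Phi_h(z).
$$
Letting $z\to v$ we obtain $\Psi(hv)=j^{\,o(v)-o(hv)}\Psi(v)$. So $j^{\,o(v)}\Psi(v)$ is $\mathcal G$-invariant, and the following
definition makes sense.

\begin{defin}\label{defE}
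The functions $E,E^-:G\to\C^\times$ are given by
$$
E(v):=j^{\,o(v)-1/2}\,\frac{\Psi(v)}{\Psi(0)},\qquad E^-(x):=E(x)\ \text{ for }x\ne0,\qquad E^-(0):=j^{-1/2}.
$$
\end{defin}

By construction,
\begin{equation}\label{invariance}
E(0)=j^{1/2},\qquad E(\tau x)=E(x),\qquad E^-(\tau x)=E^-(x),
\end{equation}
and for every $v\in\tilde\Lambda$
\begin{equation}\label{twovalues}
\frac{\Psi(v)}{j^{1/2}\,\Psi(0)}=\begin{cases}E(v)&\text{if }v_1>0,\\ E^-(v)&\text{if }v_1\le0.\end{cases}
\end{equation}
To be explicit, choose a representative $v$ of a nonzero class with $m:=((1-j^{-1})v)_1\ge0$. Then
$$
E(v)=j^{-1/2}\,\prod_{i=0}^{\ell-1}\frac{\phi(v\tau^{-i})}{\phi(0)}\;\prod_{i=0}^{m-1}\frac1{1-e(v/j+i\tau)} .
$$

\subsection{Basic identities}\label{sub32}

\begin{prop}\label{five}
a) The function $\gamma(x):=E(-x)E^-(x)$ satisfies
\begin{equation}\label{reflection}
\gamma(x+y)=\gamma(x)\,\gamma(y)\,\langle x,y\rangle\qquad\forall\,x,y\in G .
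\end{equation}
b) For all $\alpha,\beta\in G$ with $(\alpha,\beta)\ne(0,0)$,
\begin{equation}\label{fiveterm}
\sum_{x\in G}\frac{E(x+\alpha)}{E^-(x)}\,\langle x,\beta\rangle=(j^{1/2}-j^{-1/2})\,\frac{E(\alpha)\,E(\beta)}{E^-(\alpha+\beta)} .
\end{equation}
\end{prop}

\pf We evaluate one integral in two ways. The first evaluation is a version of the known five-term integral
\cite{FKV,SS}.

\medskip
\emph{Step 1. An auxiliary surface.} Write $j=c\tau-c'$ with integers $c>0$ and $c'$. Galois conjugation gives
$j^{-1}=c\tau^{-1}-c'$. Hence $j^{-1}+c\tau$ and $\tau/j+c'\tau$ are integers. Consider the group
$$
\Sigma:=(\C\times\Z)/\Z(1,c),
$$
which is a disjoint union of $c$ copies of $\C$. For $p=(z,m)$ and $p'=(z',m')$ put
\begin{gather*}
\x(p):=e(z),\qquad \y(p):=e(z/j+m\tau),\qquad w(p):=cz-m,\\
\Phi(p):=\Phi_g(z),\quad\text{where }\ g(z)=z/j+m\tau,\\
\langle p,p'\rangle:=e\Bigl(\frac{czz'-mz'-m'z}{j}-mm'\tau\Bigr)=e\bigl(z\,w(p')/j\bigr)\,\y(p')^{-m}.
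\end{gather*}
All these are well defined on $\Sigma$, and $w$ is a coordinate on each component. Introduce the points
$$
T:=(\tau,c'),\qquad S:=(0,-1),\qquad \Delta:=T-S .
$$
Then $w(T)=j$, $w(S)=1$ and $\y(T)=\x(S)=1$. Moreover, $\langle T,p\rangle=\x(p)$ and $\langle S,p\rangle=\y(p)$.
Lemma \ref{cocycle} gives
\begin{equation}\label{shifts}
\Phi(p+T)=(1-\x(p))\,\Phi(p),\qquad \Phi(p)=(1-\y(p))\,\Phi(p-S).
\end{equation}
It also shows that the zeros of $\Phi$ are the points $rS+sT$ with $r\ge0$, $s\ge1$, that the poles are the points
$rS+sT$ with $r\le-1$, $s\le0$, and that $\Phi\to1$ as $\im w\to+\infty$.

Since $j$ is irrational, the subgroup $\Z S+\Z T$ has accumulation points in every component. So a meromorphic
function on $\Sigma$ which is invariant under $S$ and $T$ is constant.

The locus $\x=\y$ consists of the points $p_v:=\bigl(v,((1-j^{-1})v)_1\bigr)$, $v\in\tilde\Lambda/\Z$. The map $v\mapsto p_v$
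is additive, and
\begin{equation}\label{diagonal}
p_\tau=\Delta,\qquad \Phi(p_v)=\Psi(v),\qquad w(p_v)=(j-1)v_1,\qquad \langle p_u,p_v\rangle=\langle u,v\rangle .
\end{equation}
The first two equalities are immediate. The third holds because both sides are additive and agree at $v=1$ and $v=\tau$.
For the fourth, write $(1-j^{-1})u=r+m\tau$. Then $\langle p_u,p_v\rangle=e((r+m\tau)v_1-mv)=e(rv_1-mv_0)$, which is
(\ref{pairing}). In particular, the bicharacter (\ref{pairing}) is symmetric.

\medskip
\emph{Step 2. Reflection.} The function $\Gamma(p):=\Phi(p)\Phi(\Delta-p)$ has neither zeros nor poles. By (\ref{shifts}),
$\Gamma(p+T)=-\x(p)\Gamma(p)$ and $\Gamma(p)=-\y(p)\Gamma(p-S)$. Hence $\Gamma(p+p')/(\Gamma(p)\langle p,p'\rangle)$ is
invariant under $S$ and $T$ as a function of $p$, and so
\begin{equation}\label{gauss}
\Gamma(p+p')\,\Gamma(0)=\Gamma(p)\,\Gamma(p')\,\langle p,p'\rangle .
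\end{equation}
By (\ref{twovalues}) we have $\Gamma(p_v)/\Gamma(0)=\gamma(v)$. This proves a).

If $\alpha=0$ and $\beta\ne0$, both sides of (\ref{fiveterm}) equal $j-1$. From now on let $\alpha\neq0$ in $G$. Choose
representatives $\alpha,\beta\in\tilde\Lambda$ such that
\begin{equation}\label{reps}
\beta_1>0,\qquad \alpha_1+\beta_1\le0 .
\end{equation}
Put $A:=p_\alpha$ and $a:=\x(A)=\y(A)$. Note that $w(A)<0$.

\medskip
\emph{Step 3. The integral.} Let
$$
h(p):=\frac{\Phi(p+A-S)}{\Phi(p+T)},\qquad \mathcal R:=\Z_{\ge0}S+\Z_{\ge0}T .
$$
The poles of $h$ form two discrete families, $\mathcal R$ and $-A-\mathcal R$. They lie in different cosets of $\Z S+\Z T$.
The coordinate $w$ is real on both, bounded below on the first and bounded above on the second.

Choose a contour $\mathcal L$ which consists of one upward path in each component, vertical outside a compact set. We require
that it has $\mathcal R$ on its right and $-A-\mathcal R$ on its left, and that it avoids the points $p_v$. Let $\chi$ be the
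indicator function of the region to the left of $\mathcal L$.

Let $C\in\Z S+\Z T$. For each of the functions $F$ used below, which decay exponentially at both ends of vertical strips,
the residue theorem gives
\begin{equation}\label{residues}
\int_{\mathcal L}\bigl(F(p+C)-F(p)\bigr)\,dz=2\pi\mathrm i\sum_p\bigl(\chi(p-C)-\chi(p)\bigr)\operatorname{Res}_p(F\,dz).
\end{equation}
We shall use the following observation.
\begin{itemize}
\item[$(*)$] If $f(p)$ and $f(p+C)$ are both holomorphic multiples of $h(p)$, then $\chi(p-C)=\chi(p)$ at every pole $p$ of $f$.
\end{itemize}
Indeed, $p$ and $p-C$ are then poles of $h$ in the same coset, so they belong to the same family.

Now define
$$
\mathcal I(B):=\int_{\mathcal L}h(p)\,\langle p,B\rangle\,dz .
$$
At the upper ends of $\mathcal L$ we have $h\to1$. At the lower ends $\Phi/\Gamma\to1$, so by (\ref{gauss}) the function $h$ is
asymptotic to a constant multiple of $\langle p,A-S-T\rangle$. Also, $|\langle p,B\rangle|$ is comparable to
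$\exp(-2\pi\im z\cdot\re w(B)/j)$. Hence $\mathcal I$ is holomorphic in the strip
$$
0<\re w(B)<j+1-w(A),
$$
whose width exceeds $j+1$.

By (\ref{shifts}), the shift by $T$ carries $(1-\x)h$ to $(1-a\x)h$, and the shift by $S$ carries $(1-\y)h$ to $(1-a\y)h$. Multiply
these functions by $\langle p,B\rangle$ and apply (\ref{residues}) and $(*)$. Whenever the arguments lie in the strip, we get
$$
(1-a\x(B))\,\mathcal I(B+T)=(1-\x(B))\,\mathcal I(B),\qquad (1-a\y(B))\,\mathcal I(B+S)=(1-\y(B))\,\mathcal I(B).
$$
The function $\Phi(B-S)/\Phi(A+B-S)$ satisfies the same equations. The quotient of the two solutions extends to $\Sigma$ by
$S$-periodicity. It is then $T$-invariant by analytic continuation, so it is constant.

To find the constant, take $B=(\eta,0)$ and let $\eta\to+0$. Then $\langle p,B\rangle=e(\eta w(p)/j)$. The divergence of $\mathcal I$
comes from the $c$ upper ends of $\mathcal L$, where $h\to1$ and $dz=dw/c$. Therefore
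$$
\eta\,\mathcal I(B)\to-\frac j{2\pi\mathrm i},\qquad
\eta\,\Phi(B-S)=\frac{\eta\,\Phi(B)}{1-e(\eta/j)}\to-\frac j{2\pi\mathrm i}\,\Phi(0).
$$
Comparing the two limits, we conclude that
\begin{equation}\label{integral}
\mathcal I(B)=\frac{\Phi(A-S)\,\Phi(B-S)}{\Phi(0)\,\Phi(A+B-S)} .
\end{equation}

\medskip
\emph{Step 4. The sum of residues.} Take $B=p_\beta$, so that $\langle\Delta,B\rangle=1$, and put
$$
f(p):=\frac{\Phi(p+A)}{\Phi(p)}\,\langle p,B\rangle,\qquad F:=\frac{\y}{\x-\y}\,f .
$$
By (\ref{shifts}),
\begin{equation}\label{fshift}
f(p)=(1-a\y)(1-\x)\,h(p)\langle p,B\rangle,\qquad f(p+\Delta)=(1-a\x)(1-\y)\,h(p)\langle p,B\rangle .
\end{equation}
The factor $\y/(\x-\y)$ is $\Delta$-invariant. Hence
$$
F(p+\Delta)-F(p)=(1-a)\,h(p)\,\langle p,B+S\rangle .
$$
Up to constants, $F$ behaves like $\langle p,B\rangle$ at the upper ends and like $\langle p,A+B-\Delta\rangle$ at the lower ends.
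So it decays, by (\ref{reps}) and (\ref{diagonal}). For the same reason $B+S$ lies in the strip. By (\ref{integral}),
(\ref{twovalues}) and (\ref{reps}), the left side of (\ref{residues}) for $C=\Delta$ is
\begin{equation}\label{lhs}
(1-a)\,\mathcal I(B+S)=\frac{\Phi(A)\,\Phi(B)}{\Phi(0)\,\Phi(A+B)}=j^{1/2}\,\frac{E(\alpha)E(\beta)}{E^-(\alpha+\beta)} .
\end{equation}

We turn to the right side. The poles of $f$ contribute nothing, by (\ref{fshift}) and $(*)$. The other poles of $F$ are the points
$p_v$. At these points $f$ is regular, and
$$
2\pi\mathrm i\,\operatorname{Res}_{p_v}(F\,dz)=\frac1{1-j^{-1}}\;\frac{\Psi(v+\alpha)}{\Psi(v)}\,\langle v,\beta\rangle .
$$
Each element of $G$ corresponds to one orbit $\{p_v+i\Delta\}_{i\in\Z}$. Along an orbit the weights $\chi(p-\Delta)-\chi(p)$ telescope.
Their total is $1$, and the part with $i\ge1$ adds up to $\chi(p_v)$. There are three cases.
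\begin{itemize}
\item If $v\not\equiv0,-\alpha$ modulo $\Lambda$, the residue is constant along the orbit.
\item For $v=0$ we have $\chi(p_v)=0$. So only the value of the residue for $i\le0$ counts. By (\ref{twovalues}) its denominator is $E^-(0)$.
\item For $v=-\alpha$ we have $\chi(p_v)=1$. So only the value for $i\ge1$ counts. By (\ref{twovalues}) its numerator is $E(0)$.
\end{itemize}
Thus the right side of (\ref{residues}) is the left side of (\ref{fiveterm}) divided by $1-j^{-1}$. Comparison with (\ref{lhs}) proves b).
\epf

\section{Hecke symmetries from quadratic units}\label{sec4}

We keep the notation of section \ref{sec3}. Let $n\ge2$, and let $\varepsilon:=q^2$ be a positive power of $\tau$. We take
$$
j:=\varepsilon^n=q^{2n}.
$$
The function $E$ is invariant under the automorphism $\varepsilon$ of $G$. This extra symmetry converts the five-term identity into the
braid relation.

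\subsection{Representations of the Hecke algebras}\label{sub41}

Let $H$ and $Z$ be the image and the kernel of $1-\varepsilon$ on $G$. Then $Z=(\varepsilon-1)^{-1}\Lambda/\Lambda$, and
$$
|G|=(q^n-q^{-n})^2,\qquad |Z|=(q-q^{-1})^2,\qquad |H|=n_q^2 .
$$
Since $\varepsilon$ preserves the bicharacter (\ref{pairing}), $H$ and $Z$ are the annihilators of each other. For $y\in H$ let $y'\in G$
denote any solution of $(1-\varepsilon)y'=y$. Then
$$
\kappa(x,y):=\langle x,y'\rangle
$$
is a well defined bicharacter on $H$. It satisfies
\begin{equation}\label{kappa}
\kappa(y,x)^{-1}=\langle x,\varepsilon y'\rangle,\qquad \kappa(x,x)=\gamma(x).
\end{equation}
Indeed, $\kappa(y,x)=\langle(1-\varepsilon)y',x'\rangle=\langle y',(1-\varepsilon^{-1})x'\rangle=\langle-\varepsilon y',x\rangle$. Also, $\gamma$ is
even and $\varepsilon$-invariant, so (\ref{reflection}) gives
$\gamma(x')=\gamma(x'-x)=\gamma(x')\gamma(x)\langle x,x'\rangle^{-1}$.

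Consider elements $u_i(x)$, $i\ge1$, $x\in H$, of a unital algebra, such that $u_i(0)=1$ and
\begin{equation}\label{chain}
\begin{gathered}
u_i(x)\,u_i(y)=\kappa(x,y)\,u_i(x+y),\qquad u_{i+1}(y)\,u_i(x)=\kappa(x,y)\,u_i(x)\,u_{i+1}(y),\\
u_i(x)\,u_k(y)=u_k(y)\,u_i(x)\qquad\text{for }|i-k|>1 .
\end{gathered}
\end{equation}

\begin{theor}\label{rep}
The elements
\begin{equation}\label{r}
r_i:=\frac1{n_q}\sum_{x\in H}E(x)\,u_i(x)
\end{equation}
satisfy the Hecke algebra relations
$$
r_i^2=1+(q-q^{-1})\,r_i,\qquad r_ir_{i+1}r_i=r_{i+1}r_ir_{i+1},\qquad r_ir_k=r_kr_i\ \text{ for }|i-k|>1 .
$$
\end{theor}

\pf The last relation is obvious. For $a\in H$ and $\beta\in G$ put
$$
\mathcal S(a,\beta):=\sum_{x\in H}\frac{E(x+a)}{E^-(x)}\,\langle x,\beta\rangle .
$$
Averaging (\ref{fiveterm}) over the coset $\beta+Z$ restricts the summation to $H$. So, unless $a=0$ and $\beta\in Z$,
\begin{equation}\label{average}
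\mathcal S(a,\beta)=\frac{q^n-q^{-n}}{|Z|}\;E(a)\sum_{z\in Z}\frac{E(\beta+z)}{E^-(a+\beta+z)} .
\end{equation}
By (\ref{kappa}) and (\ref{chain}) we have $E(-x)u_i(-x)=u_i(x)^{-1}/E^-(x)$. This gives a second expression for $r_i$:
\begin{equation}\label{r2}
r_i=\frac1{n_q}\sum_{x\in H}\frac{u_i(x)^{-1}}{E^-(x)} .
\end{equation}

\emph{The quadratic relation.} Multiply (\ref{r}) by (\ref{r2}) and use $u_i(a+x)u_i(x)^{-1}=\kappa(a,x)^{-1}u_i(a)$. With
(\ref{kappa}) this gives
$$
n_q^2\,r_i^2=\sum_{a\in H}\mathcal S(a,\varepsilon a')\,u_i(a).
$$
Let $a\ne0$ and $\beta=\varepsilon a'$. Then $a+\beta+z=a'+z\ne0$ and $\beta+z=\varepsilon(a'+z)$. By (\ref{invariance}), every term of
the sum in (\ref{average}) equals one. So $\mathcal S(a,\varepsilon a')=(q^n-q^{-n})E(a)$. For $a=0$ we compute directly:
$$
\mathcal S(0,0)=|H|+j-1=n_q^2+(q^n-q^{-n})E(0).
$$
Hence $n_q^2r_i^2=n_q^2+(q^n-q^{-n})\,n_q\,r_i$, as required.

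\medskip
\emph{The braid relation.} We may take $i=1$. Use (\ref{r2}) for the last factor of $r_1r_2r_1$ and for the first factor of $r_2r_1r_2$,
and use (\ref{r}) for all other factors. By (\ref{chain}),
\begin{align*}
u_1(a+x)\,u_2(b)\,u_1(x)^{-1}&=\kappa(a,x)^{-1}\kappa(x,b)^{-1}\,u_1(a)\,u_2(b),\\
u_2(x)^{-1}\,u_1(a)\,u_2(x+b)&=\kappa(a,x)^{-1}\kappa(x,b)^{-1}\,u_1(a)\,u_2(b).
\end{align*}
By (\ref{kappa}), the scalar factor equals $\langle x,\beta\rangle$ with $\beta:=\varepsilon a'-b'$. Therefore
\begin{align*}
n_q^3\,r_1r_2r_1&=\sum_{a,b\in H}E(b)\,\mathcal S(a,\beta)\,u_1(a)u_2(b),\\
n_q^3\,r_2r_1r_2&=\sum_{a,b\in H}E(a)\,\mathcal S(b,\beta)\,u_1(a)u_2(b).
\end{align*}
For $a=b=0$ the two coefficients are the same. If exactly one of $a,b$ vanishes, then $\beta\notin Z$, because
$(1-\varepsilon)\beta=\varepsilon a-b$. So for $(a,b)\ne(0,0)$ formula (\ref{average}) applies to both coefficients. The two results differ
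only in their denominators, which are
$$
E^-(a+\beta+z)=E^-(a'-b'+z)\qquad\text{and}\qquad E^-(b+\beta+z)=E^-\bigl(\varepsilon(a'-b'+z)\bigr).
$$
These are equal by (\ref{invariance}).
\epf

\subsection{Type $GL(n)$ Yang--Baxter matrices}\label{sub42}

It remains to realize the relations (\ref{chain}) by operators acting in neighbouring tensor factors. Guided by proposition
\ref{traces}\,c), we assume from now on that
\begin{equation}\label{params}
\tau=q^2\ \text{ if $n$ is odd},\qquad \tau=q\ \text{ if $n$ is even},\qquad t=\tau+\tau^{-1}\in\Z .
\end{equation}
Then $d:=n_q$ is a symmetric Laurent polynomial in $\tau$ with integer coefficients, so it is an integer. The number $\theta:=q^{n+1}$ is a
power of $\tau$, and
$$
1-j^{-1}=-\theta^{-1}d\,(1-\varepsilon).
$$
Hence $H=d^{-1}\Lambda/\Lambda$. With $\zeta:=e(1/d)$, formula (\ref{pairing}) gives
\begin{equation}\label{kappa2}
\kappa(\xi/d,\eta/d)=\zeta^{-\theta^{-1}\eta\wedge\xi}=\zeta^{\theta\xi\wedge\eta},\qquad \xi,\eta\in\Lambda/d\Lambda .
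\end{equation}

We impose one more condition:
\begin{equation}\label{congruence}
\text{\emph{the polynomial $X^2-tX+1$ has a root modulo $d$.}}
\end{equation}
It provides a ring homomorphism $\Lambda\to\Z/d$. Let $s$ be the image of $\theta$. Then $s$ is invertible, and
$s+s^{-1}\equiv\theta+\theta^{-1}$ modulo $d$.

Let $V=\C^d$, and let $\mathsf X,\mathsf Y$ be the clock and shift matrices with $\mathsf X^d=\mathsf Y^d=I$ and
$\mathsf X\mathsf Y=\zeta^s\mathsf Y\mathsf X$. The matrices $W(\xi):=\mathsf X^{\xi_0}\mathsf Y^{\xi_1}$, $\xi\in\Lambda/d\Lambda$, form a
basis of $\End(V)$. They are traceless for $\xi\ne0$, and
\begin{equation}\label{weyl}
W(\xi)\,W(\eta)=\zeta^{s\,\xi\wedge\eta}\,W(\eta)\,W(\xi).
\end{equation}
The operators $W(\xi)\otimes W(-s^{-1}\theta\xi)$ form a projective representation of $\Lambda/d\Lambda$. Its commutator is
$$
\zeta^{(s+s^{-1})\,\xi\wedge\eta}=\zeta^{\theta\xi\wedge\eta-\theta\eta\wedge\xi},
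$$
which is also the commutator of the cocycle (\ref{kappa2}). Two cocycles on a finite abelian group with the same commutator differ by a
coboundary. So there are roots of unity $\nu(\xi)$, with $\nu(0)=1$, such that the operators
$$
u(\xi/d):=\nu(\xi)\;W(\xi)\otimes W(-s^{-1}\theta\xi)
$$
satisfy $u(x)u(y)=\kappa(x,y)u(x+y)$. We arrive at the main result.

\begin{theor}\label{main}
Let $n\ge2$ and $q>1$ satisfy the conditions {\rm(\ref{params})} and {\rm(\ref{congruence})}, and let $d=n_q$. Then
\begin{equation}\label{R}
R:=\frac1d\sum_{\xi\in\Lambda/d\Lambda}E(\xi/d)\,\nu(\xi)\;W(\xi)\otimes W(-s^{-1}\theta\xi)
\end{equation}
is an irreducible Hecke symmetry of type $GL(n)$ on $V=\C^d$. It is strict skew invertible, with $D_R=q^{-n}I$.
\end{theor}

\pf Let $u_i(x)$ be $u(x)$ acting in the factors $i$ and $i+1$. The operators $u_{i+1}(\eta/d)$ and $u_i(\xi/d)$ share one factor. There
(\ref{weyl}) gives
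$$
W(\eta)\,W(-s^{-1}\theta\xi)=\zeta^{\theta\xi\wedge\eta}\;W(-s^{-1}\theta\xi)\,W(\eta).
$$
So all relations (\ref{chain}) hold, and $R$ satisfies (\ref{hecke}) by theorem \ref{rep}.

Only the term $\xi=0$ contributes to either partial trace of $R$, and $E(0)=q^n$. Thus (\ref{kac}) holds. By proposition \ref{traces}, $R$ is
irreducible and of type $GL(n)$.

Finally, both tensor factors in (\ref{R}) run over bases of $\End(V)$, and all the coefficients are nonzero. Hence $R$ is skew invertible. The
value of $D_R$ follows from (\ref{kac}).
\epf

\begin{cor}\label{families}
For every odd $n\ge3$ and every positive even integer $m$, there is an irreducible Hecke symmetry of type $GL(n)$ with $q-q^{-1}=m$ and
$\dim V=n_q$.
\end{cor}

\pf The integer $t=m^2+2$ is even. So all the integers $\tau^i+\tau^{-i}$ are even, and $d$ is odd. The number $f:=(q^n+q^{-n})/(q+q^{-1})$ is
an integer, and $(m^2+4)f^2=m^2d^2+4$. Hence $f$ is invertible modulo $d$, and the discriminant $t^2-4=m^2(m^2+4)$ is congruent to $(2m/f)^2$.
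Thus (\ref{congruence}) holds.
\epf

\begin{rem}{\rm
For $q=1+\sqrt2$ and $n=3,5,7,\dots$ the dimensions are $7,41,239,\dots$\,. The corollary does not exhaust the theorem.
For $n=3$ we have $t=d-1$, so every $d>3$ which divides a number of the form $X^2+X+1$ occurs: $d=7,13,19,21,31,\dots$\,.
For $n=5$ the golden ratio gives $t=3$ and $d=11$, with the root $X=5$.
For $n=4$ one can take $t=26$ and $d=4\cdot13\cdot337$. Indeed, $1$ and $5$ are roots modulo $4$ and $13$ respectively, and modulo the prime
$337\equiv1\pmod 8$ the discriminant is $-2$, which is a square.
}\erem\end{rem}

\begin{rem}\label{rem-stark}{\rm
For $x\ne0$ the summands $E(x)u(x)$ and $E(-x)u(-x)$ of $dR$ are mutually inverse. The matrices $u(x)$ are monomial, and their nonzero entries
are roots of unity. So an automorphism of $\C$ which carries all $E(x)$, $x\ne0$, to the unit circle carries $R$ to a Hermitian matrix. Such
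automorphisms are expected on the basis of Stark's conjectures, see \cite{Ko,AFK}. We neither prove nor use their existence.
}\erem\end{rem}

\subsection{Quantum matrix algebras; orthogonal and symplectic types}\label{sub43}

The general theory \cite{GPS,IOP} applies to the matrices (\ref{R}), and their $R$-trace is $q^{-n}\Tr$. For instance, consider the reflection
equation algebra, defined by $RM_1RM_1=M_1RM_1R$ with $M_1=M\otimes I$. The ordinary traces $\Tr M^i$ are central in it, and the $d\times d$
matrix $M$ satisfies a Cayley--Hamilton identity of degree $n$.

We also obtain new input for the orthogonal and symplectic theories. Recall from \cite{OP} that a matrix of type $O(k)$ is a skew invertible
Yang--Baxter matrix which represents the Birman--Murakami--Wenzl algebras with parameters $q$ and $\mu=q^{1-k}$, and whose last nonzero
antisymmetrizer is the $k$-th one and has rank one.

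\begin{cor}
Let $R$ be as in theorem \ref{main}. For every $k\ge2n$ there is a Yang--Baxter matrix of type $O(k)$ on a space $\hat V\supset V$ of dimension
$k+2(d-n)$ whose restriction to $V\otimes V$ is $R$. If $k$ is even, the same holds for the type $Sp(k)$.
\end{cor}

\pf By \cite{Hai}, the comodule category of the Hopf algebra attached to a Hecke symmetry of type $GL(n)$ depends, as a braided category, only on
$q$ and $n$. So there is a faithful tensor functor $\mathcal F$ from $\Rep GL_q(n)$ to vector spaces which sends the vector representation to $V$ and
the standard Hecke symmetry to $R$.

Restrict the representations of $SO_q(k)$ to the Levi subgroup $GL_q(n)\times SO_q(k-2n)$. Then apply $\mathcal F$ in the first factor and the
forgetful functor in the second. The vector representation goes to $\hat V=V\oplus\C^{k-2n}\oplus V^*$. The standard $O(k)$ type matrix goes to a
Yang--Baxter matrix on $\hat V$ which extends $R$.

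This matrix satisfies exactly the same relations as the standard one, because the functor is faithful. It is skew invertible, because it is the image
of the braiding of a rigid object. Its last antisymmetrizer has rank one, because tensor functors send invertible objects to lines. The symplectic case
is identical.
\epf

\section{Hermitian matrices of height three}\label{sec5}

In this section $d>3$ is an odd integer and $q>1$ is defined by $3_q=d$. Equivalently, $2_q=\sqrt{d+1}$.

We use Kuperberg's description \cite{Ku1} of $\Rep SU_q(3)$. The morphisms between tensor products of the vector representation and its dual are spanned
by \emph{webs}. These are oriented planar trivalent graphs in which each vertex is a source or a sink. All relations follow from planar isotopy and three
local rules:
\begin{itemize}
\item[(W1)] a circle equals $3_q$;
\item[(W2)] a bigon equals $2_q$ times an edge;
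\item[(W3)] a square equals the sum of the two planar ways of joining its four legs in pairs.
\end{itemize}
We have changed the sign of the sinks with respect to \cite{Ku1}. With this choice, the Hermitian adjoint of a web is its mirror image with the arrows
reversed.

A unitary fiber functor $\mathcal F$ is \emph{of Kac type} if $\dim\mathcal F(X)$ equals the quantum dimension of $X$ for every object $X$. By Woronowicz's
duality \cite{Wo}, such a functor defines a compact quantum group with involutive antipode and with the given representation category.

\subsection{Equiangular lines and the square relation}\label{sub51}

\begin{defin}
A function $\psi:\Z/d\to\C$ is fiducial if for all $a,b\in\Z/d$
\begin{equation}\label{fiducial}
Q_\psi(a,b):=\sum_y\psi(y)\,\overline{\psi(y+a)}\;\psi(y+a+b)\,\overline{\psi(y+b)}=\delta_{a,0}+\delta_{b,0}.
\end{equation}
\end{defin}

Setting $a=0$ and summing over $b$ gives $\|\psi\|^2=\sqrt{d+1}=2_q$. After a Fourier transform in $b$, condition (\ref{fiducial}) says that the images of
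$\psi$ under the clock and shift matrices span $d^2$ equiangular lines \cite{Kh}. Zauner \cite{Za} conjectured that fiducial functions exist for every $d$.

Choose invertible elements $a_1,a_2,a_3\in\Z/d$ with zero sum, for instance $1,1,-2$. For any $\psi$ define a tensor $\omega\in(\C^d)^{\otimes3}$ by
\begin{equation}\label{omega}
\omega(x_1,x_2,x_3):=\begin{cases}\psi(y)&\text{if }(x_2-x_3,\;x_3-x_1,\;x_1-x_2)=(a_1y,\,a_2y,\,a_3y),\\
0&\text{if there is no such }y.\end{cases}
\end{equation}

\begin{lem}\label{square}
For every $\psi$,
\begin{equation}\label{bigon}
\sum_{u,v}\omega(x,u,v)\,\overline{\omega(x',u,v)}=\|\psi\|^2\,\delta_{x,x'} .
\end{equation}
The function $\psi$ is fiducial if and only if
\begin{equation}\label{sq}
\sum_{u,u',v,v'}\omega(x,u,v)\,\overline{\omega(x',u,v')}\;\omega(x'',u',v')\,\overline{\omega(x''',u',v)}
=\delta_{x,x'}\delta_{x'',x'''}+\delta_{x,x'''}\delta_{x',x''} .
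\end{equation}
The same holds with the free indices in the second or in the third position.
\end{lem}

\pf On the support of $\omega$, any two of the four variables $x_1,x_2,x_3,y$ determine the other two. This gives (\ref{bigon}).

In (\ref{sq}) the four arguments of $\psi$ are $u-v$, $u-v'$, $u'-v'$ and $u'-v$, each divided by $a_1$. So they have the form $y$, $y+a$, $y+a+b$, $y+b$.
The support conditions then read
$$
x'=x+a_3a,\qquad x''=x+a_3a-a_2b,\qquad x'''=x-a_2b .
$$
If $x+x''\ne x'+x'''$, both sides of (\ref{sq}) vanish. Otherwise $a$ and $b$ are determined and $y$ is free. The left side is then $Q_\psi(a,b)$, and the
right side is $\delta_{a,0}+\delta_{b,0}$.

The last assertion follows by permuting $a_1,a_2,a_3$ cyclically.
\epf

\begin{theor}\label{sic}
Let $d>3$ be odd, let $3_q=d$, and let $\psi$ be a fiducial function on $\Z/d$.
\begin{itemize}
\item[a)] The category $\Rep PSU_q(3)$ has a unitary fiber functor of Kac type.
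\item[b)] Suppose also that $\psi(sy)=\psi(y)$ for some $s$ with $s^2+s+1\equiv0\pmod d$, and take $(a_1,a_2,a_3)=(1,s,s^2)$. Then $\Rep SU_q(3)$ has a
unitary fiber functor of Kac type, and
\begin{equation}\label{R3}
R^{x_1x_2}_{x_1'x_2'}:=q\,\delta_{x_1,x_1'}\,\delta_{x_2,x_2'}-\sum_v\omega(x_1,x_2,v)\,\overline{\omega(x_1',x_2',v)}
\end{equation}
is a Hermitian irreducible Hecke symmetry of type $GL(3)$ on $\C^d$.
\end{itemize}
\end{theor}

\pf We begin with b). A cyclic rotation of $(x_1,x_2,x_3)$ replaces $y$ by $sy$ in (\ref{omega}). So $\omega$ is cyclically symmetric.

Evaluate a web as a sum over all labelings of its internal edges and circles by $\Z/d$. A source contributes $\omega$, with its edges read counterclockwise. A sink
contributes $\overline\omega$, with its edges read clockwise. This evaluation is invariant under isotopy. It respects compositions, tensor products and adjoints. A
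circle gives $d=3_q$, which is (W1). The rules (W2) and (W3) are (\ref{bigon}) and (\ref{sq}).

Passing to direct sums and direct summands, we obtain a unitary fiber functor on $\Rep SU_q(3)$. It sends the closure of a web to the ordinary trace of the
corresponding operator, so it is of Kac type. The standard Hecke symmetry is $q-2_qa^{(2)}$, and its image is the Hermitian matrix (\ref{R3}). By (\ref{bigon}), both
partial traces of (\ref{R3}) equal $(qd-2_q)I=q^3I$. Proposition \ref{traces} now applies.

\medskip
For a), colour the regions of a web by $\Z/3$. The leftmost region has colour $0$, and the colour increases by one when an edge is crossed from its left to its right.
Give each edge the colour which is missing from its two sides. The three edges at a vertex then have different colours. Evaluate the web as before, but put the label of
the edge of colour $i$ in the $i$-th position of $\omega$ or $\overline\omega$, reading positions modulo $3$. No symmetry of $\omega$ is needed.

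The legs of a bigon or of a square all have the colour of its inner region. So (W1)--(W3) again follow from lemma \ref{square}. If the centre of $SU_q(3)$ acts trivially
on a tensor product, its rightmost region has colour $0$. On such objects the evaluation therefore respects tensor products. These objects generate $\Rep PSU_q(3)$, and
the argument ends as before.
\epf

\subsection{Dimension seven and property (T)}\label{sub52}

Let $d=7$, so that $q=1+\sqrt2$. The following fiducial function was found by Appleby \cite{Ap}. We verify it, to keep the example self-contained. Choose $z$ with
$|z|=1$ and $z+\bar z=\sqrt q$, and put
\begin{equation}\label{psi7}
\psi(0)=r:=-\sqrt{2q},\qquad \psi(1)=\psi(2)=\psi(4)=z,\qquad \psi(3)=\psi(5)=\psi(6)=\bar z .
\end{equation}
Then $\psi(2y)=\psi(y)$, and $2^2+2+1=7$. For $b\ne0$ we have
$$
Q_\psi(0,b)=Q_\psi(b,0)=2r^2+5=9+4\sqrt2,\qquad Q_\psi(0,0)=r^4+6=2\,(9+4\sqrt2).
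$$
Since $Q_\psi(2a,2b)=Q_\psi(a,b)$ and $Q_\psi(-a,b)=\overline{Q_\psi(a,b)}$, it remains to compute $Q_\psi(1,b)$ for $b\ne0$. These are the cyclic autocorrelations of the
sequence
$$
\bigl(\psi(y)\overline{\psi(y+1)}\,\bigr)_{y=0}^{6}=(r\bar z,\;1,\;z^2,\;\bar z^2,\;z^2,\;1,\;r\bar z).
$$
Put $c_i:=z^i+\bar z^i$. Then $r^2=2+2\sqrt2$, $rc_1=-2-\sqrt2$, $c_2=\sqrt2-1$ and $c_4=1-2\sqrt2$. Hence
$$
Q_\psi(1,\pm1)=r^2+rc_1+c_2+c_4=0,\qquad Q_\psi(1,\pm2)=Q_\psi(1,\pm3)=1+c_2+rc_1c_2=0 .
$$
So $(9+4\sqrt2)^{-1/4}\psi$ is fiducial, and theorem \ref{sic}\,b) applies with $s=2$.

\begin{cor}
There is a compact quantum group of Kac type, with a fundamental representation of dimension seven, whose representation category is unitarily monoidally equivalent to
that of $SU_q(3)$, $q=1+\sqrt2$. Its discrete dual has Kazhdan's property {\rm(T)}.
\end{cor}

\pf The quantum group exists by theorem \ref{sic}\,b) and Woronowicz's duality. For positive $q\ne1$ the category $\Rep SU_q(3)$ has property (T) \cite{Ar,PV}. The dual of
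a compact quantum group of Kac type has property (T) if and only if its representation category does \cite{Ar,PV}.
\epf

\begin{rem}{\rm
The same argument applies to every fiducial function with the symmetry required in theorem \ref{sic}\,b). Exact solutions of this kind are known for $d=19$ \cite{Ap} and for
further primes of the form $m^2+3$ \cite{ABGHM}. Discrete quantum groups with property (T) were constructed earlier, from triangle presentations, by Vaes and Valvekens \cite{VV}.
}\erem\end{rem}

\end{document}
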